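\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\E{\mathbb E}
\newcommand\Z{\mathbb Z}
\newcommand\sC{\mathcal C}
\newcommand\sG{\mathcal G}
\newcommand\sR{\mathcal R}
\newcommand\ind{\mathbf 1}
\newcommand\dec{\operatorname{dec}}
\newcommand\capa{\operatorname{cap}}

\begin{document}
\title{\textbf{Information recovery and mixing for the color record of a random walk in every dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Color the sites of $\Z^d$ independently with two or more colors. The \emph{color record} is the sequence of colors met by a symmetric random walk whose jumps have exponential tails. We prove that this record is Bernoulli if and only if $d\ge3$, and weak Bernoulli if and only if $d\ge4$. For $d\le3$, the records of two walks reveal whether they were read from the same unknown scenery, and even how often the walks intersected. For $d=4$ the walks still intersect infinitely often, but this cannot be detected from the colors. The results settle, for these walks, a question of den Hollander and Steif.
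\end{abstract}

\section{Introduction}

Let $\xi$ be a random coloring of $\Z^d$, called the scenery, and let $S$ be an independent random walk. An observer who is told neither the positions nor the steps of the walk sees only the color record
\[
\chi_t:=\xi(S_t).
\]
Scenery reconstruction asks the observer to recover $\xi$, up to symmetries, from $\chi$. This requires the walk to be recurrent. The basic step of reconstruction, however, makes sense in every dimension: can the observer recognize a place that has been visited before? In terms of ergodic theory, how strongly does the distant future of $\chi$ depend on its past?

Benjamini and Kesten \cite{BK} studied how to distinguish two given sceneries. Matzinger \cite{Mat} reconstructed a two-color scenery along simple random walk on $\Z$. Bounded jumps were treated by L\"owe, Matzinger and Merkl \cite{LMM} and by Lember and Matzinger \cite{LeM}. Hart, Machado and Matzinger \cite{HMM} allowed jumps with exponential tails, for five colors and walks close to the simple one. L\"owe and Matzinger \cite{LM} treated the plane with many colors. All of these reconstruction methods rely on repeated returns to the same place.

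The ergodic theory of the record goes back to Keane and den Hollander \cite{KdH}. It is well understood when the steps are recorded along with the colors, which gives the $T,T^{-1}$ process. Kalikow \cite{Kal} proved that this process is not Bernoulli for simple random walk on $\Z$. Den Hollander and Steif \cite{dHS} showed that on $\Z^d$ it is Bernoulli exactly when $d\ge3$, and weak Bernoulli exactly when $d\ge5$. The second threshold is the one at which two independent walks stop intersecting infinitely often.

The positive statements pass to $\chi$ alone. In their survey \cite[Section 2.3]{survey}, den Hollander and Steif ask which of the negative statements do. They list two. Hoffman \cite{Hof} proved, using Matzinger's reconstruction, that $\chi$ is not Bernoulli for simple random walk on $\Z$. Steif \cite{St} proved that $\chi$ is not a finitary factor of an i.i.d.\ process in any dimension. To our knowledge, the Bernoulli property for $d=2$ and the weak Bernoulli property for $d=3,4$ have remained undecided, even for simple random walk. We decide all three cases. In dimension four, the answer for $\chi$ is the opposite of the answer for the $T,T^{-1}$ process.

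The setting is as follows. The colors form a finite set $\sC$ with $q\ge2$ elements. The scenery is i.i.d., with a marginal law $\pi$ that charges every color. The walk $(S_t)_{t\in\Z}$ has $S_0=0$, and its i.i.d.\ steps $X_t=S_t-S_{t-1}$ have a law $\mu$ such that
\begin{gather}
\mu(x)=\mu(-x)\quad\text{for all }x,\label{c1}\\
\text{the support of $\mu$ generates }\Z^d,\label{c2}\\
\E e^{c|X_1|}<\infty\quad\text{for some }c>0.\label{c3}
\end{gather}
These conditions are assumed throughout. The stationary process $\chi$ is \emph{Bernoulli} if it is isomorphic to an i.i.d.\ process. It is \emph{weak Bernoulli} if $\beta_n\to0$, where $\beta_n$ is the total variation distance between the joint law of $(\chi_t)_{t\le0}$ and $(\chi_t)_{t\ge n}$ and the product of their laws.

\begin{theorem}\label{main}
The color record is Bernoulli if and only if $d\ge3$. It is weak Bernoulli if and only if $d\ge4$.
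\end{theorem}

The second assertion has a statistical form. Let $S'$ be an independent copy of $S$ and put $\chi'_t:=\xi(S'_t)$. Write $P_{\rm same}$ for the joint law of $(\chi_t)_{t\ge0}$ and $(\chi'_t)_{t\ge0}$. Write $P_{\rm diff}$ for the product of their laws, which describes two walks in independent sceneries.

\begin{theorem}\label{test}
If $d\le3$, then $P_{\rm same}$ and $P_{\rm diff}$ are mutually singular. If $d\ge4$, then $P_{\rm same}$ is absolutely continuous with respect to $P_{\rm diff}$.
\end{theorem}

For $d\le3$ much more can be recovered. For time intervals $U,V\subset[1,n]$, let
\[
I(U,V):=\#\{(s,t)\in U\times V: S_s=S'_t\}.
\]
The natural size of this count is $n^{2-d/2}$.

\begin{theorem}\label{count}
Let $d\le3$. For every large $n$ and all intervals $U,V\subset[1,n]$, there is a function $\Phi$ of the first $2n$ letters of $\chi$ and $\chi'$ such that
\[
P\bigl(|\Phi-I(U,V)|>n^{2-d/2-1/200}\bigr)\le Cn^{-1/100}.
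\]
\end{theorem}

The function $\Phi$ uses $\mu$ and $\pi$, but nothing about the realization of the scenery. Reading a single record forwards and backwards from a given time, we can count self-intersections in the same way. So in $\Z^3$ two colors reveal when the walk closes its large loops, although the walk is transient.

Section~\ref{s:simple} introduces the ideas through three simplified problems. Section~\ref{s:finger} constructs a fingerprint by which a place can be recognized. We use it in Section~\ref{s:count} to prove Theorem~\ref{count}, and in Section~\ref{s:bern} to disprove the Bernoulli property for $d\le2$. Section~\ref{s:four} treats $d\ge4$, and Section~\ref{s:end} completes the proofs. The constants $c,C>0$ depend only on $\mu$ and $\pi$ and may change from line to line.

\section{Three simplified problems}\label{s:simple}

The first two problems are motivation only. The third is solved by a lemma that we use later.

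\subsection{Comparing two records when the steps are visible}

If the steps are known, we compare the colors at the intersections of the two paths. This works for $d\le4$. If the steps are hidden, we must search through $n^2$ pairs of times, so a match should carry a large multiple of $\log n$ bits of evidence. In $\Z^3$ there are about $\sqrt n$ intersections, and we can afford to wait for one at which both walks do something unlikely and informative. In $\Z^4$ there are only about $\log n$ intersections. Evidence and search cost are then of the same order, and a finer comparison is needed.

\subsection{Reading the scenery along many random walks}

Suppose we see the records of $J$ independent walks of length about $R^2$, all started at the origin. A single walk can imitate this by returning to the origin $J$ times, an event of probability $e^{-O(J\log R)}$. We want to extract far more than $J\log R$ reproducible bits.

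To do so, we place $m\gg J$ labeled landmarks within distance of order $R$, at a cost of $O(\log R)$ bits each. As in the one-point algorithm of \cite{HMM}, we stop when a known word is read and average the color seen a fixed time later. This gives a weighted average of the scenery around the landmark. Each new time scale contributes $c\log R$ further bits, so with many scales the gain exceeds the cost by any desired factor.

\subsection{Two colorings with a hidden matching}

Let $V$ be a finite set and $\sR$ a countable set disjoint from it. A \emph{matching} $\mathsf m$ is an injective map from a subset of $V$ into $\sR$. Under $P_0$ the points of $V\cup\sR$ are colored independently according to $\pi$. The law $P_{\mathsf m}$ is the same, except that each $t$ in the domain of $\mathsf m$ copies the color of $\mathsf m(t)$. Second moment bounds of the following type are standard in detection problems; see \cite{HK,LPP,BP}.

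\begin{lemma}\label{match}
Let $\mathsf m,\tilde{\mathsf m}$ be i.i.d.\ random matchings. Let $Z$ be the number of cycles in their union, a shared edge counting as a cycle. Then
\[
\|\E P_{\mathsf m}-P_0\|_{TV}^2\le\E q^Z-1 .
\]
\end{lemma}

\begin{proof}
The density $dP_{\mathsf m}/dP_0$ is a product over the edges of $\mathsf m$. An edge whose ends have colors $a,a'$ contributes $\ind\{a=a'\}/\pi(a)$. The union of two matchings consists of paths and cycles. In the $P_0$-expectation of the product of the two densities, a path contributes $\sum_a\pi(a)=1$ and a cycle contributes $\sum_a1=q$. Hence the density of $\E P_{\mathsf m}$ has second moment $\E q^Z$. Now apply Cauchy--Schwarz.
\end{proof}

\section{A fingerprint for a place}\label{s:finger}

Write $p_t(x)=P(S_t=x)$ and $g_t=(p_t+p_{t+1})/2$. Let $\Lambda$ be the subgroup generated by the sums of two steps. Its index is one or two, and $S_t$ lies in a deterministic coset $\Lambda_t$ of $\Lambda$. We use the following standard estimates \cite{LL}:
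\begin{gather}
p_t(x)\le Ct^{-d/2},\qquad p_t(x)\ge ct^{-d/2}\ \ (x\in\Lambda_t,\ |x|\le3\sqrt t,\ t\text{ large}),\label{llt}\\
P\bigl(\max_{s\le t}|S_s|\ge r\bigr)\le Ce^{-c\min(r^2/t,\,r)},\label{tail}\\
|p_t(x+z)-p_t(x)|\le C|z|t^{-(d+1)/2}\quad(z\in\Lambda),\label{grad}\\
\|g_t(\cdot+z)-g_t\|_2\le C|z|t^{-d/4-1/2}\quad(z\in\Z^d).\label{grad2}
\end{gather}
The last two follow by Fourier inversion. The characteristic function of $\mu$ has modulus less than one except at $0$ and, when $\Lambda\ne\Z^d$, at one other point $\theta_0$. There it equals $-1$, and $e^{i\theta_0\cdot z}=1$ for $z\in\Lambda$.

This section proves the following. The word ``fingerprint'' is borrowed from \cite{LeM}, where a different one is constructed for walks on $\Z$.

\begin{proposition}\label{finger}
Let $d\le3$ and $\varepsilon>0$. For every large enough $b$ there are an even integer $T\le b^{20}$ and a function $F$ on $\sC^{T+1}$, which may take a blank value $*$, with the following property. Writing $F(\chi)=F(\chi_0,\dots,\chi_T)$,
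\[
P(F(\chi)=v)\le e^{-b}\quad\text{for all }v\ne*,\qquad
\kappa:=P\bigl(F(\chi)=F(\chi')\ne*\bigr)\ge e^{-\varepsilon b}.
\]
\end{proposition}

Call two of the colors $0$ and $1$. Let $R$ be a large integer.

\subsection{Labels}

\begin{lemma}\label{label}
There are constants $Q,C_1$ such that for every large $R$ there exist
\begin{itemize}
\item integers $k,h$ with $Q^k\ge R^{20}$ and $h\le C_1\log R$;
\item a set $U_0$ of at most $C_1\log R$ sites, all within $C_1\log R$ of the origin;
\item a map $\dec:\sC^h\to\{1,\dots,Q\}^k$, and a coloring $\zeta_a$ of $U_0$ for each $a\in\{1,\dots,Q\}^k$,
\end{itemize}
such that, in every scenery extending $\zeta_a$, we have $\dec(\chi_0,\dots,\chi_{h-1})=a$ with probability at least $R^{-1/10}$.
\end{lemma}

\begin{proof}
Let $\rho$ be a large integer and $z_j=(5\rho j,0,\dots,0)$. Divide time into $k$ stages of length $2\rho^2$, numbered from $0$, so that $h=2\rho^2k$. Let $U_0$ be the union of the balls of radius $10\rho$ around $z_0,\dots,z_{k-1}$. The $j$th symbol of $\dec$ is the element of $\{1,\dots,Q\}$ nearest to $Q$ times the frequency of color $1$ in the first half of stage $j$.

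Suppose that stage $j$ begins within $\rho$ of $z_j$. We ask the walk to stay within $2\rho$ of $z_j$ during the first half, to stay within $10\rho$ of $z_j$ throughout, and to end within $\rho$ of $z_{j+1}$. By Donsker's theorem this has probability at least some $c_0>0$, uniformly for large $\rho$.

Let $L(x)$ be the number of visits to $x$ in the first half of the stage. By \eqref{llt}, $\E\sum_xL(x)^2\le C\rho^3$. So, given $Q$, we can fix $\rho$ so large that with probability at least $c_0/2$ the above holds and also $\sum_xL(x)^2\le\rho^4/(2Q^2)$. Call the stage successful in this case.

Now color the sites within $2\rho$ of $z_j$ independently, using $1$ with probability $a_j/Q$ and $0$ otherwise. These balls are disjoint. Give the rest of $U_0$ color $0$. Conditionally on a path whose stages are all successful, the symbols are decoded independently. By Chebyshev's inequality each is correct with probability at least $1/2$. Hence, with probability at least $(c_0/4)^k$, the walk stays in $U_0$ and the output is $a$. Some realization $\zeta_a$ of the coloring does at least as well as this average. Take $k=\lceil20\log R/\log Q\rceil$, with $Q$ so large that $(c_0/4)^k\ge R^{-1/10}$.
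\end{proof}

\subsection{The fingerprint algorithm}

Fix an integer $M$, to be chosen in terms of $\varepsilon$. The constants $c,C$ will not depend on $M$, but the meaning of ``$R$ large'' will. Put
\[
m=\lfloor R^{d-2/5}\rfloor,\qquad J=\lceil R^{d-1/2}\rceil,\qquad K=\lceil R^{3/10}\rceil,
\]
and, for $1\le j\le M$,
\[
t_j=\lceil R^{1/20}\rceil\lceil\log R\rceil^{4j},\qquad \Delta_j=R^{-1/100}t_j^{-d/4}.
\]
Thus $R^{1/20}\le t_j\le R^{1/10}$. Choose points $x_1,\dots,x_m\in[0,R]^d$ at mutual distances at least $R^{1/10}$. Put $U_i=x_i+U_0$ and $U=\bigcup_{i\ge1}U_i$.

We first work in a \emph{planted model}. Labels $a_1,\dots,a_m$ are drawn independently and uniformly from $\{1,\dots,Q\}^k$. The scenery is the translate of $\zeta_{a_i}$ on $U_i$, and is i.i.d.\ with law $\pi$ off $U$. We observe the records of $J$ independent walks of length $2R^2$ from the origin, which we call \emph{traces}.

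Let $f(a)=\ind\{a=1\}-\pi(1)$. Our target is the integer vector $\mathsf v(\xi)$ with coordinates $\lfloor H_{ij}/\Delta_j\rfloor$, where
\[
H_{ij}:=\sum_{y\notin U,\ |y-x_i|\le\sqrt{t_j}\log R}g_{t_j}(y-x_i)\,f(\xi(y)).
\]

\noindent\textbf{Algorithm.} In each trace, let $\sigma_i$ be the first time $s\le R^2+h$ at which the last $h$ colors decode to $a_i$, if there is such a time. If for some $i$ it exists in fewer than $K$ traces, output $*$. Otherwise let $\hat H_{ij}$ be the average of
\[
\tfrac12\bigl(f(\chi_{\sigma_i+t_j})+f(\chi_{\sigma_i+t_j+1})\bigr)
\]
over the first $K$ traces in which $\sigma_i$ exists. Output the vector $\hat{\mathsf v}$ with coordinates $\lfloor\hat H_{ij}/\Delta_j\rfloor$.

\subsection{Combinatorial aspects of the algorithm}

Let $A$ be the event that every trace ends within $R^3$ of the origin, $\hat{\mathsf v}\ne*$, and $\|\hat{\mathsf v}-\mathsf v(\xi)\|_\infty\le1$. Put $\phi_j(x)=\sum_yg_{t_j}(y-x)f(\xi(y))$. Consider the following events.

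\begin{description}
\item[$B_1$:] No trace has a step longer than $\log^2R$.
\item[$B_2$:] Whenever $h$ consecutive colors of a trace decode to $a_i$, the trace visits $U_i$ at one of those $h$ times.
\item[$B_3$:] For every $i$, the time $\sigma_i$ exists in at least $K$ traces.
\item[$B_4$:] For all $i,j$ for which $\hat H_{ij}$ is defined, it is within $K^{-1/2}\log R$ of the average of $\phi_j(S_{\sigma_i})$ over the traces used.
\item[$B_5$:] For all $i,j$ and all $|z|\le\log^4R$,
\[
\Bigl|\sum_{y\notin U}\bigl(g_{t_j}(y-x_i-z)-g_{t_j}(y-x_i)\bigr)f(\xi(y))\Bigr|\le t_j^{-d/4-1/2}\log^6R .
\]
\end{description}

\begin{lemma}
For large $R$, $B_1\cap\dots\cap B_5\subset A$.
\end{lemma}

\begin{proof}
By $B_1$ the traces end within $R^3$ of the origin, and by $B_3$ the output is not blank. By $B_1$ and $B_2$ we have $|S_{\sigma_i}-x_i|\le\log^4R$. For $|z|\le\log^4R$,
\[
|\phi_j(x_i+z)-H_{ij}|\le t_j^{-d/4-1/2}\log^6R+Ct_j^{-d/2}\log R+Ce^{-c\log^2R}.
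\]
The first term comes from $B_5$, and the second bounds the contribution of $U_i$. The third bounds, by \eqref{tail}, the contribution of the other landmarks and the effect of the truncation in $H_{ij}$. Since $t_j^{-1/4}\le R^{-1/80}$, the sum is $o(\Delta_j)$. The error allowed by $B_4$ is also $o(\Delta_j)$, because $\Delta_j\ge R^{-0.085}$. Hence $|\hat H_{ij}-H_{ij}|<\Delta_j$.
\end{proof}

\subsection{High probability of the events $B_1,\dots,B_5$}

Each of the five events has probability tending to one. For $B_1$ this follows from \eqref{c3}.

For $B_2$, condition on the paths. Colors read outside $U_i$ are independent of $a_i$, so they decode to $a_i$ with probability $Q^{-k}$. Thus $P(B_2^c)\le2mJR^2R^{-20}$.

For $B_3$, by \eqref{llt} a trace hits $x_i$ by time $R^2$ with probability at least
\[
\sum_{t\le R^2}p_t(x_i)\Big/\sum_{t\le R^2}p_t(0)\ge cR^{1-d}.
\]
By Lemma~\ref{label}, it then reads $a_i$ with probability at least $R^{-1/10}$. Given the scenery and the labels, the number of traces in which $\sigma_i$ exists is therefore binomial with mean at least $cR^{2/5}$. Chernoff's bound applies.

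For $B_4$, fix $i$ and condition on the scenery, the labels and the traces up to the stopping times $\sigma_i\wedge(R^2+h)$. The terms averaged in $\hat H_{ij}$ are then independent and bounded by one, with means $\phi_j(S_{\sigma_i})$. By Hoeffding's inequality, each pair $(i,j)$ fails with probability at most $2e^{-c\log^2R}$.

For $B_5$, Hoeffding's inequality and \eqref{grad2} give the same bound for each triple $(i,j,z)$.

We may therefore \emph{fix} the labels so that $P(A)\ge1/2$. With probability at least $1/3$, the planted scenery is then \emph{good}, meaning that $P(A\mid\xi)\ge1/4$.

\subsection{From the planted model to a single record}

\begin{lemma}\label{spread}
In the planted model, $P(\mathsf v(\xi)=v)\le R^{-mM/200}$ for every $v$.
\end{lemma}

\begin{proof}
The sums $H_{ij}$ for different $i$ involve disjoint sets of sites. Fix $i$ and $j$. The annulus $\sqrt{t_j}/2\le|y-x_i|\le\sqrt{t_j}$ avoids $U$ and all sites that occur in $H_{ij'}$ for $j'<j$. It contains at least $ct_j^{d/2}$ sites, each with weight at least $ct_j^{-d/2}$ in $H_{ij}$.

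We use the Kolmogorov--Rogozin inequality \cite[Chapter III]{Pet} in the following form. A sum of $N$ independent terms $w_yf(\xi(y))$ with all $w_y\ge w>0$ lies in a given interval of length $\Delta$ with probability at most $C(1+\Delta/w)N^{-1/2}$. So, given the colors off the annulus, $\lfloor H_{ij}/\Delta_j\rfloor$ takes each value with probability at most
\[
C(t_j^{-d/4}+\Delta_jt_j^{d/4})\le CR^{-1/100}\le R^{-1/200}.
\]
Multiply these bounds over $j$ and $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{finger}]
Let $R$ be the least integer with $b\le mM\log R/400$. For large $b$ we also have $b\ge mM\log R/800$. Put $T=J(2R^2+2R^6)$, which is at most $b^{20}$.

Cut $[0,T]$ into $J$ rounds of equal length. Apply the algorithm to the first $2R^2$ steps of each round, and call the output $F_0$. A value $v\ne*$ is \emph{popular} if $P(F_0(\chi)=v)>e^{-b}$ in the original i.i.d.\ model. Define $F$ by replacing popular values of $F_0$ with $*$. This gives the first assertion.

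There are at most $e^b$ popular values. By Lemma~\ref{spread}, in the planted model $\mathsf v(\xi)$ is within sup-distance one of a popular value with probability at most $e^b3^{mM}R^{-mM/200}=o(1)$. So with probability at least $1/4$, the planted scenery is good and $\mathsf v(\xi)$ has no popular value within distance one. Fix such a scenery.

If a round starts at the origin and its trace ends within $R^3$, then by \eqref{llt} the round ends at the origin with conditional probability at least $R^{-10}$. Therefore $F(\chi)$ is non-blank and within distance one of $\mathsf v(\xi)$ with probability at least $R^{-10J}/4$. There are $3^{mM}$ such values. By Cauchy--Schwarz, two independent walks in this scenery produce the same non-blank value with probability at least $3^{-mM}R^{-20J}/16$.

Finally, the planted model with fixed labels is the i.i.d.\ model conditioned on the colors of at most $C_1m\log R$ sites. Since $J\le m$ and $3^M\le R$ for large $R$, we obtain
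\[
\kappa\ge e^{-C_2m\log R}\ge e^{-800C_2b/M},
\]
with $C_2$ independent of $M$. Choose $M\ge800C_2/\varepsilon$.
\end{proof}

In the next two sections we take $b=100\log n$ and $\varepsilon=10^{-5}$. Then $T$ is bounded by a power of $\log n$, and
\begin{equation}\label{param}
P(F(\chi)=v)\le n^{-100}\quad(v\ne*),\qquad\kappa\ge n^{-1/1000}.
\end{equation}
We also use the following observation. Suppose that several pieces of path have independent increments. Then, for any sets of words $E_i$,
\begin{multline}\label{disj}
P(\text{the ranges are pairwise disjoint, and record $i$ is in $E_i$ for all $i$})\\
\le\prod_iP(\text{record $i$ is in }E_i).
\end{multline}
Indeed, given paths with disjoint ranges the records are independent, and the conditional law of each depends only on its own increments.

\section{Recovering the intersections}\label{s:count}

\begin{proof}[Proof of Theorem~\ref{count}]
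Let $M_{st}$ be the indicator of
\[
F(\chi_s,\dots,\chi_{s+T})=F(\chi'_t,\dots,\chi'_{t+T})\ne*.
\]
Put $Z_{st}=S_s-S'_t$. We only consider pairs $(s,t)\in U\times V$ with $Z_{st}\in\Lambda$. This is a deterministic parity condition, and it holds at every intersection.

Let $\omega_s$ and $\omega'_t$ be the increments of the two pieces of length $T$, and put $r=2T\log^2n$. Let $\tilde M_{st}=M_{st}$ if $|Z_{st}|\le r$ and both pieces stay within $r/2$ of their starting points. Let $\tilde M_{st}=0$ otherwise. By \eqref{c3}, \eqref{param} and \eqref{disj}, with probability at least $1-1/n$ we have $\tilde M_{st}=M_{st}$ for all $s,t\le n$.

There is a function $\psi$ such that $\E[\tilde M_{st}\mid S,S']=\psi(Z_{st},\omega_s,\omega'_t)$. Define
\[
\bar\kappa=\sum_{z\in\Lambda}\E\psi(z,\omega_0,\omega'_0),\qquad
\Phi=\bar\kappa^{-1}\sum_{s,t}M_{st},\qquad
W_{st}=\bar\kappa^{-1}\tilde M_{st}-\ind\{Z_{st}=0\}.
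\]
The term $z=0$ shows that $\bar\kappa\ge\kappa/2$. Hence $|W_{st}|\le2n^{1/1000}\ind\{|Z_{st}|\le r\}$. By Chebyshev's inequality it suffices to prove
\begin{equation}\label{var}
\E\Bigl(\sum_{s,t}W_{st}\Bigr)^2\le Cn^{4-d-1/50}.
\end{equation}

Consider two pairs $(s,t)$ and $(s',t')$ with $s\le s'$. Write $Z=Z_{st}$ and $Z'=Z_{s't'}$. Put
\[
u_1=s,\qquad u_2=t\wedge t',\qquad u_3=s'-s,\qquad u_4=|t-t'|.
\]
The difference $Z'-Z$ is a sum of $u_3+u_4$ steps. Both $Z$ and $Z'$ contain the sum $S_{u_1}-S'_{u_2}$, which is independent of those steps. So \eqref{llt} gives
\begin{equation}\label{two}
P(Z=z,Z'=z')\le C\prod_{i=1}^4(1+u_i)^{-d/4}.
\end{equation}
Let $L=n^{9/10}$. By \eqref{two}, the terms with some $u_i<L$ contribute at most $Cr^{2d}n^{2/1000}n^{4-d-1/40}$ to \eqref{var}, which is small enough.

Now suppose that all $u_i\ge L$. Given the paths, $W_{st}$ and $W_{s't'}$ are independent unless $|Z|,|Z'|\le r$ and $|S_s-S_{s'}|\le3r$. This event confines three independent sums, each of at least $L$ steps, to balls of radius $Cr$. Its probability is therefore at most $Cr^{3d}L^{-3d/2}$. Up to an error $Cn^{2/1000}r^{3d}L^{-d-1/2}$, we may thus replace each $W$ by its conditional mean
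\[
w(z,\omega,\omega'):=\bar\kappa^{-1}\psi(z,\omega,\omega')-\ind\{z=0\}.
\]

Condition on the four pieces, which are independent. Let $Y$ and $Y'$ be the displacements of $\omega_s$ and $\omega'_{t\wedge t'}$. They lie in $\Lambda$, because $T$ is even. With $a=u_1+u_2$, $u=u_3-T$ and $v=u_4-T$, the conditional probability of $\{Z=z,Z'=z'\}$ is
\begin{align*}
&\textstyle\sum_yp_v(y)\,p_a(z)\,p_u(z'-z-Y+Y'+y)&&\text{if }t<t',\\
&\textstyle\sum_yp_v(y)\,p_a(z+Y'+y)\,p_u(z'-z-Y-Y'-y)&&\text{if }t>t'.
\end{align*}
For $z,z'\in\Lambda$ of norm at most $r$, \eqref{llt} and \eqref{grad} show that this differs from its value at $z=z'=Y=Y'=0$ by at most $C(r+|Y|+|Y'|)L^{-d-1/2}$. That value does not depend on $z$, $z'$ or the pieces. It contributes nothing, because $\sum_{z\in\Lambda}\E w(z,\omega_0,\omega'_0)=0$. Hence
\[
|\E W_{st}W_{s't'}|\le Cn^{2/1000}r^{3d}L^{-d-1/2}\le n^{-d-1/10}.
\]
Summing over at most $n^4$ terms proves \eqref{var}.
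\end{proof}

\section{The record is not Bernoulli in dimensions one and two}\label{s:bern}

We use a multiscale argument in the manner of Kalikow \cite{Kal}. The fingerprint supplies the first scale, for which Kalikow uses the visible steps. Let $d\le2$, and fix $n$ large, with $F$ as in \eqref{param}.

\subsection{The score of a word in a scenery}

For a scenery $\eta$, let $E(\eta)$ be the set of words of length $n$ whose first $T+1$ letters have a fingerprint $v\ne*$ with $P(F(\chi)=v\mid\xi=\eta)\ge\kappa/2$. Since $\kappa=\E\sum_{v\ne*}P(F(\chi)=v\mid\xi)^2$, we have
\begin{equation}\label{base}
P(\chi_{[0,n)}\in E(\xi))\ge\kappa/2,\qquad P(\chi_{[0,n)}\in E(\eta))\le n^{-20}\ \text{ for every fixed }\eta.
\end{equation}
The second bound holds because $E(\eta)$ involves at most $2/\kappa$ fingerprints.

Put $n_0=n$ and $n_{k+1}=n_k^2$. Define $s_0(w,\eta)=\ind\{w\in E(\eta)\}$. Cut a word $w$ of length $n_{k+1}$ into $n_k$ blocks $w^i$ of length $n_k$, and define
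\[
s_{k+1}(w,\eta)=\frac1{n_k}\sum_i\ \max_{|x|\le n_{k+1}}s_k\bigl(w^i,\eta(x+\cdot)\bigr).
\]
We write $s_k(\chi,\eta)$ for the score of $\chi_{[0,n_k)}$. By induction,
\begin{equation}\label{lip}
|s_k(w,\eta)-s_k(w^*,\eta)|\le\frac n{n_k}\,\#\{t:w_t\ne w^*_t\}.
\end{equation}
Taking for $x$ the true position at the start of each block, and using Chebyshev's inequality, we get $\E s_{k+1}(\chi,\xi)\ge\E s_k(\chi,\xi)-C/n_{k+1}$. Hence
\begin{equation}\label{true}
\E s_k(\chi,\xi)\ge\kappa/3\quad\text{for all }k.
\end{equation}

\begin{lemma}\label{false}
For every fixed $\eta$ and every $k$, $\E s_k(\chi,\eta)\le3n^{-1/10}$.
\end{lemma}

\begin{proof}
Put $\lambda_0=0$ and $\lambda_{k+1}=\lambda_k+n_k^{-1/10}$. It suffices to show that
\[
P(s_k(\chi,\eta)>\lambda_k)\le n_k^{-20}\quad\text{for all }\eta.
\]
For $k=0$ this is \eqref{base}. Assume it for $k$, and write $N=n_k$.

We first claim that, except with probability $N^{-50}$, the range of each of the $N$ blocks meets the ranges of at most $N^{0.8}$ blocks. By \eqref{tail} we may assume that every block stays within $N^{0.6}$ of its starting point. Consider the walk $(S_{iN})_{0\le i<N}$. Looking at its first coordinate, we see that its expected number of visits to any ball of radius $2N^{0.6}$ is at most
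\[
1+\sum_{i=1}^NCN^{0.6}(iN)^{-1/2}\le CN^{0.6}.
\]
By the Markov property, the number of visits exceeds $N^{0.8}/3$ with probability at most $Ce^{-cN^{0.2}}$. Applying this forwards and backwards from each block proves the claim.

If $s_{k+1}(\chi,\eta)>\lambda_{k+1}$, then more than $N^{0.9}$ blocks have a score above $\lambda_k$ in some translate of $\eta$ by at most $N^2$. On the event of the claim, three of them have pairwise disjoint ranges. By \eqref{disj} and a union bound over blocks and translates,
\[
P(s_{k+1}(\chi,\eta)>\lambda_{k+1})\le N^{-50}+\bigl(N\cdot CN^{2d}\cdot N^{-20}\bigr)^3\le N^{-40}.\qedhere
\]
\end{proof}

\subsection{Excluding a coding from an i.i.d.\ process}

\begin{proposition}\label{nonbern}
For $d\le2$, the record $\chi$ is not a factor of a finite-valued i.i.d.\ process.
\end{proposition}

\begin{proof}
The argument is the one behind Thouvenot's extremality property of Bernoulli processes. Suppose that $\chi$ has the law of $\Psi(\Theta)$, where $\Theta$ is i.i.d.\ and $\Psi$ commutes with the shift. Given $\alpha>0$, choose $j$ and a function of $\Theta_{[-j,j]}$ that equals $\Psi(\Theta)_0$ with probability at least $1-\alpha$.

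Let $N=n_k$. Construct $\Theta$ so that $\Psi(\Theta)_{[0,N)}=\chi_{[0,N)}$, and so that $\Theta$ is conditionally independent of $\xi$ given this word. Since $S$ is independent of $\xi$, the mutual information satisfies
\[
\mathrm I(\xi;\Theta_{[-j,N+j]})\le\mathrm I(\xi;\chi_{[0,N)}\mid S)\le\E\#\{S_0,\dots,S_{N-1}\}\,\log q=o(N).
\]
The last step uses recurrence.

Marton's inequality \cite{Mar} states that a law with relative entropy $D$ with respect to a product law on $l$ coordinates can be coupled to that product law with at most $\sqrt{lD/2}$ mismatches on average. Apply it conditionally on $\xi$. We obtain a copy $\Theta^*$ of $\Theta$, independent of $\xi$, that differs from $\Theta$ in an expected number $o(N)$ of places in $[-j,N+j]$.

Then $\chi^*=\Psi(\Theta^*)$ is a copy of $\chi$ independent of $\xi$. It differs from $\chi$ in an expected number of at most $2\alpha N+o(N)$ places in $[0,N)$. Letting $k\to\infty$, we get from \eqref{lip}, \eqref{true} and Lemma~\ref{false} that
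\[
\kappa/3\le3n^{-1/10}+2\alpha n.
\]
Since $\alpha$ is arbitrary and $n$ is large, this contradicts \eqref{param}.
\end{proof}

\section{Hiding the intersections in dimension four}\label{s:four}

We prove slightly more than is needed, since one of the two walks may be revealed completely.

\begin{proposition}\label{wb}
Let $d\ge4$. The total variation distance between the joint law of $(S'_t,\chi'_t)_{t\ge0}$ and $(\chi_t)_{t\ge n}$ and the product of their laws tends to zero as $n\to\infty$.
\end{proposition}

Let $\sR=\{S'_t:t\ge0\}$, $H=\{t\ge1:S_t\in\sR\}$ and $G=\sum_{t\ge0}p_t$. By \eqref{llt}, for every $x$,
\begin{equation}\label{EG}
\E G(S_t-x)\le Ct^{1-d/2},\qquad\text{and so}\qquad P(t\in H)\le Ct^{1-d/2}.
\end{equation}
For $d\ge5$ this is summable. With probability tending to one the two records then use disjoint sets of sites, and the proposition follows. From now on $d=4$.

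The plan is to find many steps of $S$ that can be permuted without changing the law of its record. Permuting them moves the walk on many scales, and this hides the intersections with $\sR$.

\subsection{Free steps}

For $j\ge3$ put $\ell_j=2^{2^j}$ and $D_j=\ell_j^{7/8}$. A \emph{$j$-window} is an interval of times $(i\ell_j,(i+1)\ell_j]$ with $i\in\Z$. Its \emph{grid times} are the odd multiples of $D_j$ that it contains. The $D_j$ are distinct powers of two, so a time is a grid time of at most one window.

Fix linearly independent vectors $e,e'$ in the support of $\mu$. A grid time $a$ is \emph{marked} if $X_a=\pm e$. A \emph{rearrangement} of $S$ is obtained by permuting, in every window, the steps at the marked times of that window.

\begin{definition}
A marked time $a$ of a window $W$ is \emph{free} if, in every rearrangement, $S_u\ne S_v$ for all $u<a\le v$ such that $u$ or $v$ lies in $W$.

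The \emph{margins} of a $j$-window are its first and its last $4^{-j}\ell_j$ times, and the rest is its \emph{core}. The window is \emph{flexible} if each margin contains at least $\ell_j^{1/9}$ of the window's free times with step $e$, and at least as many with step $-e$.
\end{definition}

The set of free times is the same for all rearrangements of $S$. Exchanging the steps at two free times $a<b$ of $W$ translates the positions at the times in $[a,b)\subset W$ and fixes all increments that do not straddle $a$ or $b$. By freeness, a position inside $[a,b)$ differs from a position outside it, both before and after the exchange. So permuting free steps within their windows does not change the set $\{(u,v):S_u=S_v\}$.

Let $\sG$ be generated by $S'$, the rearrangement class of $S$, and the steps at the marked times that are not free. We have just shown that the coincidences $S_u=S_v$ are $\sG$-measurable. Given $\sG$, the free steps of each window are arranged uniformly at random, independently for different windows.

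Suppose that $u$ is in the core of a flexible $j$-window $W$, and permute the free steps of $W$ uniformly. Let $N\le\ell_j^{1/8}$ be their number. Let $N_1,N_2$ count those at times $\le u$ and $>u$, and let $N_\pm$ count those equal to $\pm e$. The number of steps $e$ among the first $N_1$ is hypergeometric, with variance
\[
\frac{N_1N_2N_+N_-}{N^2(N-1)}\ge\frac{\ell_j^{2/9}}{4N}\ge\frac14\ell_j^{7/72}.
\]
A log-concave law on $\Z$ with variance $\sigma^2$ has atoms of size at most $C/\sigma$. So, for large $j$,
\begin{equation}\label{anti}
\text{$S_u$ takes each value with probability at most }\ell_j^{-1/25}.
\end{equation}

\subsection{Combinatorial aspects}

Let $\mathcal J_k=\{j:k-\sqrt k\le j\le k-2\}$. For large $k$ and a constant $C_*$, consider the following events.

\begin{description}
\item[$B^k$:] The set $H_k:=H\cap(0,\ell_k]$ has at most $4^k$ points.
\item[$C^k$:] For each $j\in\mathcal J_k$, every $j$-window contains at most $C_*(k-j+\log k)2^j$ points of $H_k$.
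\item[$D^k$:] For each $j\in\mathcal J_k$, every point of $H_k$ larger than $\ell_j$ lies in the core of a flexible $j$-window.
\end{description}

\begin{lemma}\label{good}
If $C_*$ is large enough, then $\sum_kP\bigl((B^k\cap C^k\cap D^k)^c\bigr)<\infty$.
\end{lemma}

We prove this in Section~\ref{s:good}, and first draw the conclusion.

\begin{proof}[Proof of Proposition~\ref{wb} for $d=4$]
Let $\Gamma_n$ be the event that $B^k$, $C^k$ and $D^k$ hold for all $k$ with $\ell_k\ge n$. By Lemma~\ref{good}, $P(\Gamma_n)\to1$.

Fix $N>n$. Let $V$ be the set of $t\in[n,N]$ such that $S_t\notin\{S_n,\dots,S_{t-1}\}$. It is $\sG$-measurable, and the word $\chi_{[n,N]}$ is determined by $\sG$ and the colors $\chi_t$, $t\in V$. On $\Gamma_n$, let $\mathsf m$ be the matching $t\mapsto S_t$ from $V\cap H$ into $\sR$. Off $\Gamma_n$, let $\mathsf m$ be empty.

Given the paths, on $\Gamma_n$ the colors of $V\cup\sR$ have law $P_{\mathsf m}$. If they had law $P_0$ instead, the resulting word would have the law of $\chi_{[n,N]}$ and would be independent of $(S',\chi')$. Let $\tilde S$ be a conditionally independent copy of $S$ given $\sG$, with matching $\tilde{\mathsf m}$. Apply Lemma~\ref{match} conditionally on $\sG$. The distance in the proposition, restricted to $[n,N]$, is then at most
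\[
P(\Gamma_n^c)+(\E q^Z-1)^{1/2}.
\]

Let $A\subset V$ be the set of times lying on the cycles. Then $Z\le|A|$, $A\subset H$, and $\tilde S_u\in S(A)$ for every $u\in A$. Also, $A$ is empty off $\Gamma_n$. We claim that for large $n$, on $\Gamma_n\cap\{t\in H\}$,
\begin{equation}\label{claim}
\E\bigl[q^{|A|}\ind\{\max A=t\}\bigm|S,S'\bigr]\le t^{-1/200}.
\end{equation}
With \eqref{EG}, this gives $\E q^Z-1\le C\sum_{t\ge n}t^{-1-1/200}$ uniformly in $N$, and the proposition follows.

To prove \eqref{claim}, let $\ell_{k-1}<t\le\ell_k$ and suppose that $\max A=t$. We choose a \emph{skeleton} of $A$. First choose $t$ and give it level $k-2$. Then go through $j\in\mathcal J_k$ in decreasing order. In each $j$-window other than $(0,\ell_j]$ that meets $A$ and contains no point chosen so far, choose one point of $A$ and give it level $j$. Write $j(u)$ for the level of a chosen point $u$, and $W(u)$ for the $j(u)$-window containing it. Put
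\[
w=\sum_{u\text{ chosen}}2^{j(u)}.
\]

Let $m_j\ge1$ be the number of chosen points of level at least $j$. The set $A$ meets at most $m_j+1$ of the $j$-windows. So $C^k$ gives $|A|\le2m_jC_*(k-j+\log k)2^j$. Summing over the levels,
\[
2w\ge\sum_{j\in\mathcal J_k}m_j2^j\ge\frac{|A|}{2C_*}\sum_{j\in\mathcal J_k}\frac1{k-j+\log k}\ge c|A|\log k .
\]
The factor $\log k$ makes the number of colors irrelevant: for large $k$ we have $q^{|A|}\le2^{w/100}$.

Now fix a possible skeleton, that is, a subset of $H_k$ with levels that could result from this procedure. We bound the probability that $\tilde S_u\in S(H_k)$ for all of its points $u$. First reveal the arrangements of $\tilde S$ in all windows other than the $W(u)$. Then reveal those in the windows $W(u)$, by decreasing level.

The position $\tilde S_u$ depends only on the arrangements in windows that contain $u$. No window revealed after $W(u)$ contains $u$. So $\tilde S_u$ becomes known when $W(u)$ is revealed. By $D^k$, \eqref{anti} and $B^k$, it falls in $S(H_k)$ with conditional probability at most $4^k2^{-2^{j(u)}/25}$.

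Multiply these bounds, include the factor $2^{w/100}$, and sum over skeletons. Each skeleton contains $t$ at level $k-2$. Each other point of $H_k$ is either absent or has one of at most $k$ levels. Hence the left side of \eqref{claim} is at most
\[
4^k\,2^{-0.03\cdot2^{k-2}}\Bigl(1+k4^k\,2^{-0.03\cdot2^{k-\sqrt k}}\Bigr)^{4^k}\le2^{-2^k/200}\le t^{-1/200}
\]
for large $k$.
\end{proof}

\subsection{Regular pieces of path}

It remains to prove Lemma~\ref{good}. The estimates below follow the approach of Lawler \cite{Law} to four-dimensional intersections. We include proofs because we need the paths to be separated by a growing distance.

Recall that $G(x)\asymp(1+|x|)^{-2}$ \cite[Section 4.3]{LL}. With \eqref{llt} this gives $\E G(S_t)^{3/2}\le Ct^{-3/2}$. By H\"older's inequality, for any event $B$,
\begin{equation}\label{holder}
\E[G(S_t)\ind_B]\le CP(B)^{1/3}/t.
\end{equation}

For a finite set $A$, the walk from $x$ hits $A$ with probability $\sum_{y\in A}G(x-y)\mathrm e_A(y)$. Here $\mathrm e_A$ is the equilibrium measure, whose total mass is $\capa(A)$. Capacity is monotone and subadditive, and a ball of radius $r\ge1$ has capacity at most $Cr^2$. By \eqref{EG}, from any starting point,
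\begin{equation}\label{hit}
P(\text{the walk visits $A$ at or after time }t)\le C\capa(A)/t.
\end{equation}

Let $I$ consist of $\ell$ consecutive times. Call the piece $(S_s)_{s\in I}$ \emph{regular} if the potential $\sum_{s\in I}G(x-S_s)$ is
\begin{itemize}
\item at most $C_0\log\ell$ for all $x$, and
\item at least $c_0\log\ell$ for all $x$ within distance $\ell^{1/3}$ of $S(I)$.
\end{itemize}
Integrating the lower bound against the equilibrium measure shows that, for a regular piece,
\begin{equation}\label{cap}
\capa\bigl(\text{the $\ell^{1/3}$-neighborhood of }S(I)\bigr)\le C\ell/\log\ell.
\end{equation}

\begin{lemma}\label{reg}
For suitable $c_0,C_0>0$ and all large $\ell$, a piece of length $\ell$ is regular with probability at least $1-\ell^{-2}$.
\end{lemma}

\begin{proof}
Take $I=[0,\ell)$. For the upper bound, let $\phi=G*G^{3/2}$, so that $\phi(x)\asymp(1+|x|)^{-1}$. Then $\phi-\mu*\phi=G^{3/2}\ge\gamma G\phi$ for some $\gamma>0$. Hence, for every $x$,
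\[
\phi(S_t-x)\exp\Bigl(\gamma\sum_{s<t}G(S_s-x)\Bigr)
\]
is a supermartingale. By \eqref{tail} we may restrict to the event $\max_{s\le\ell}|S_s|\le\ell$. On it, the potential is bounded for $|x|>2\ell$. For $|x|\le2\ell$ we have $\phi(S_\ell-x)\ge c/\ell$, so the potential exceeds $C_0\log\ell$ with probability at most $C\ell^{1-\gamma C_0}$. Take $C_0$ large and sum over $x$.

For the lower bound, fix $t\in I$. Put $Y_s=S_{t\pm s}-S_t$, with the sign chosen so that $t\pm s\in I$ for $s\le\ell/3$. Let $\zeta_0=|Y_1|$ and
\[
\zeta_i=2^{-i/2}\max_{2^{i-1}\le s\le2^i}|Y_s-Y_{2^{i-1}}|\qquad(i\ge1).
\]
These variables are independent and have uniformly exponential tails by \eqref{tail}. So, except with probability $\ell^{-4}$,
\[
\sum_{s\le\ell}|Y_s|s^{-3/2}\le C\sum_{i\le1+\log_2\ell}\zeta_i\le C\log\ell.
\]
Suppose that this holds and that $|x-S_t|\le\ell^{1/3}$. For $\ell^{2/3}\le s\le\ell/3$ put $y_s=(1+|x-S_{t\pm s}|)/\sqrt s$. Then $y_s\le2+|Y_s|/\sqrt s$, so $\sum y_s/s\le C\log\ell$. By H\"older's inequality,
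\[
c\log\ell\le\sum\frac1s\le\Bigl(\sum\frac{y_s}s\Bigr)^{2/3}\Bigl(\sum\frac1{sy_s^2}\Bigr)^{1/3}.
\]
The last sum is therefore at least $c\log\ell$, and it is at most a constant times the potential at $x$. Take a union bound over $t$.
\end{proof}

\subsection{Most windows are flexible}

A rearrangement changes any increment $S_v-S_u$ by at most
\begin{equation}\label{move}
C_3|v-u|^{1/8}.
\end{equation}
To see this, let $l=v-u>0$. For each $j$, only the two $j$-windows partly covered by $(u,v]$ matter. If $D_j\le l$, they contribute at most $C\min(l,\ell_j)/D_j\le C\min(l,\ell_j)^{1/8}$. The sum of these bounds over such $j$ is at most $Cl^{1/8}$, since at most one $j$ has $D_j\le l\le\ell_j$. The grid times of all levels with $D_j>l$ are multiples of the smallest such $D_j$, so at most one of them lies in $(u,v]$.

Given a time $a$, consider the independent walks
\[
Y^+_s=S_{a+s}-S_a,\qquad Y^-_s=S_{a-1-s}-S_{a-1}\qquad(s\ge0).
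\]
Put $C_4=|e|+2C_3$, and let $k_0$ be a large constant. For $k\ge k_0$, let $\Omega_k=\Omega_k(a)$ be the event that:
\begin{enumerate}
\item[(i)] the first $2^{k_0}$ steps of $Y^\pm$ all equal $\pm e'$;
\item[(ii)] for each $k_0<i\le k$, the pieces of $Y^+$ and $Y^-$ over $(2^{i-1},2^i]$ are regular, and
\[
|Y^+_s-Y^-_{s'}|>C_42^{i/8}\quad\text{whenever }\max(s,s')\in(2^{i-1},2^i].
\]
\end{enumerate}
This event depends only on the steps within distance $2^k$ of $a$, and not on $X_a$. If it holds and $X_a=\pm e$, then in every rearrangement
\begin{equation}\label{local}
S_{a-1-s'}\ne S_{a+s}\qquad(0\le s,s'\le2^k).
\end{equation}
For $s,s'\le2^{k_0}$ this is because the difference equals $\pm e+(s+s')e'$. Otherwise it follows from (ii) and \eqref{move}.

\begin{lemma}\label{omega}
If $k_0$ is large enough, there is $C_5$ such that for all large $k$,
\[
P(\Omega_k)\ge(1-C_5/k)P(\Omega_{k-1})\qquad\text{and}\qquad P(\Omega_k)\ge ck^{-C_5}.
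\]
\end{lemma}

\begin{proof}
Let $k_1=\lceil3k_0/2\rceil$. Given (i), the following holds with probability tending to one as $k_0\to\infty$. All pieces with $k_0<i\le k_1+1$ are regular, and $Y^\pm$ stays within $2^{0.8k_0}$ of $\pm2^{k_0}e'$ during $[2^{k_0},2^{k_1+1}]$. This implies (ii) for $k=k_1+1$. So $P(\Omega_{k_1+1})\ge P(\Omega_{k_1})/2>0$.

Let $k\ge k_1+2$. Condition on both walks up to time $2^{k-2}$, and suppose that $\Omega_{k-2}$ holds. By Lemma~\ref{reg}, the pieces with $i=k-1,k$ are regular except with probability $C4^{-k}$.

If those of $Y^-$ are regular, then the $C_42^{k/8}$-neighborhood of $Y^-[0,2^k]$ has capacity at most $C2^k/k$. Indeed, by \eqref{cap} each piece with $i>0.7k$ contributes at most $C2^i/i$, and the earlier points contribute at most $C2^{0.7k}2^{k/4}$ in total. By \eqref{hit}, the walk $Y^+$ visits this neighborhood after time $2^{k-1}$ with conditional probability at most $C/k$. The same holds with the walks exchanged. Thus
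\[
P(\Omega_{k-1})-P(\Omega_k)\le\frac Ck\,P(\Omega_{k-2}),
\]
with $C$ independent of $k_0$. Choose $k_0$ so that $C/k_1\le1/4$. By induction, $P(\Omega_k)\ge(1-2C/k)P(\Omega_{k-1})\ge P(\Omega_{k-1})/2$. Both assertions follow.
\end{proof}

\begin{lemma}\label{flex}
For large $j$, a $j$-window is flexible with probability at least $1-2^{-j/2}$.
\end{lemma}

\begin{proof}
Let $W$ be the window, and write $K=2^j$ and $\ell=\ell_j=2^K$. Fix a margin and one of the two steps $\pm e$. Let $N_k$ count the grid times $a$ of $W$ in this margin at which $X_a$ is this step and $\Omega_k(a)$ holds. Put $K'=K-\lceil(C_5+4)\log_2K\rceil$. By Lemma~\ref{omega},
\[
\nu:=\E N_{K'}\ge c\ell^{1/8}K^{-C_5-2}.
\]
Each indicator in $N_{K'}$ is independent of all but $C2^{K'}/D_j\le C\nu/K^2$ of the others. By Chebyshev's inequality, $P(N_{K'}<\nu/2)\le C/K^2$. Lemma~\ref{omega} also gives $\E(N_{K'}-N_{K+1})\le C\nu(\log K)/K$. Hence $N_{K+1}\ge\nu/4\ge\ell^{1/9}$, except with probability $C(\log K)/K$.

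For the times counted by $N_{K+1}$, \eqref{local} verifies the condition for freeness for all pairs $u,v$ within distance $\ell$ of $W$. By \eqref{move}, all these times are free provided that
\begin{equation}\label{far}
|S_u-S_v|>C_3|u-v|^{1/8}\quad\text{whenever $u\in W$ and }\operatorname{dist}(v,W)>\ell.
\end{equation}

Condition on the piece over $W$, and suppose that it is regular. If \eqref{far} fails with $\operatorname{dist}(v,W)\in(2^i,2^{i+1}]$, where $i\ge K$, then the walk run forwards or backwards from $W$ visits the $C2^{i/8}$-neighborhood of $S(W)$ after time $2^i$. This neighborhood has capacity at most $C\ell/K$ for $i\le2K$, by \eqref{cap}, and at most $C\ell2^{i/4}$ for every $i$. By \eqref{hit}, the probability that \eqref{far} fails is at most
\[
C\sum_{i\ge K}\frac{\ell\,2^{-i}}K+C\sum_{i>2K}\ell\,2^{-3i/4}\le\frac CK.
\]
Adding up over the two margins and the two steps, the total failure probability is at most $C(\log K)/K\le K^{-1/2}$.
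\end{proof}

\subsection{High probability of the events $B^k$, $C^k$ and $D^k$}\label{s:good}

We now prove Lemma~\ref{good}. By \eqref{EG}, $\E|H_k|\le\sum_{t\le\ell_k}\E G(S_t)\le C2^k$. So $B^k$ fails with probability at most $C2^{-k}$.

Fix $j\in\mathcal J_k$. There are at most $\sqrt k$ such $j$. Below, $W$ ranges over the $j$-windows in $(0,\ell_k]$, and $G_W:=\sum_{t\in W}G(S_t)$. By Lemma~\ref{reg} and \eqref{holder}, the probability that $H$ meets a window whose piece is not regular is at most $C2^k\ell_j^{-2/3}$. This is summable over $j$ and $k$, so we need only consider regular windows.

\emph{The event $C^k$.} Given $S$, we have
\[
|H\cap W|\le\Sigma:=\sum_{v\ge0}\#\{t\in W:S_t=S'_v\},\qquad\E[\Sigma\mid S]=G_W.
\]
If $W$ is regular, the mean of $\Sigma$ is at most $b:=C_0\log\ell_j$ for every starting point of $S'$. The Markov property then gives Kac's moment bound $\E[\Sigma^r\mid S]\le r!\,b^{r-1}G_W$. Hence $\E[e^{\Sigma/2b}-1\mid S]\le G_W/b$, and for $\lambda\ge1$,
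\[
P(|H\cap W|>\lambda2^j\mid S)\le Ce^{-c\lambda}2^{-j}G_W.
\]
Taking expectations and summing over $W$ gives $Ce^{-c\lambda}2^{k-j}$. For $\lambda=C_*(k-j+\log k)$ with $C_*$ large, this is at most $k^{-3}$, which is summable over $j$ and $k$.

\emph{The event $D^k$.} By \eqref{EG}, the expected number of points of $H_k$ that are larger than $\ell_j$ and lie in margins of $j$-windows is at most $C4^{-j}2^k$.

If $W$ is regular, the lower bound on the potential and the strong Markov property of $S'$ give
\[
P(H\cap W\ne\emptyset\mid S)\le C2^{-j}G_W.
\]
By Lemma~\ref{flex} and \eqref{holder}, the probability that $H$ meets a regular window that is not flexible is therefore at most $C2^{k-j}2^{-j/6}$. Since $j\ge k-\sqrt k$, both bounds are summable over $j$ and $k$. This proves Lemma~\ref{good}, and with it Proposition~\ref{wb}.\qed

\section{Classification of the color record}\label{s:end}

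By \eqref{c1}, the walk $(S_{-t})_{t\ge0}$ is an independent copy of $(S_t)_{t\ge0}$. So the reversed past of $\chi$ may play the role of $\chi'$, and Proposition~\ref{wb} shows that $\chi$ is weak Bernoulli for $d\ge4$.

\begin{lemma}\label{ac}
If $\chi$ is weak Bernoulli, then $P_{\rm same}\ll P_{\rm diff}$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be a $P_{\rm diff}$-null set. Let $\mathcal N_n$ consist of the pairs $(v,w)$ such that $(uv,w)\in\mathcal N$ for some $u\in\sC^n$ with $P(\chi_{[0,n)}=u\mid\chi_{[n,\infty)}=v)>0$. As there are finitely many $u$, the set $\mathcal N_n$ is null for the product of the laws of $\chi_{[n,\infty)}$ and $\chi'$. Therefore
\[
P_{\rm same}(\mathcal N)\le P\bigl((\chi_{[n,\infty)},\chi')\in\mathcal N_n\bigr)\le\beta_n\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{test}]
The case $d\ge4$ follows from Lemma~\ref{ac}. Let $d\le3$, and let $n$ run through the powers of two. Let $I_n$ and $\Phi_n$ be the intersection count and its estimate for $U=V=[1,n]$.

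By \eqref{llt} and \eqref{two}, $\E I_n\ge cn^{2-d/2}$ and $\E I_n^2\le Cn^{4-d}$. The Paley--Zygmund inequality shows that the event
\[
\limsup_n\,n^{d/2-2}I_n>0
\]
has positive probability. Permuting finitely many steps changes $I_n$ by at most a constant plus a constant times the number of visits to finitely many sites up to time $n$. By \eqref{llt} and Borel--Cantelli, this is almost surely $o(n^{2-d/2})$. So the event has probability one, by the Hewitt--Savage law.

By Theorem~\ref{count} and Borel--Cantelli, $P_{\rm same}$-almost surely $\Phi_n>0$ for infinitely many $n$. On the other hand, \eqref{param} gives $P_{\rm diff}(\Phi_n>0)\le n^{-98}$. So $P_{\rm diff}$-almost surely $\Phi_n=0$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have seen that $\chi$ is weak Bernoulli for $d\ge4$. For $d\le3$ it is not, by Theorem~\ref{test} and Lemma~\ref{ac}.

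For $d\le2$ it is not Bernoulli, by Proposition~\ref{nonbern}. For $d\ge3$ the walk is transient. Den Hollander and Steif \cite{dHS} proved that $(X_t,\chi_t)_{t\in\Z}$ is Bernoulli for every transient walk, and factors of Bernoulli processes are Bernoulli \cite{Orn}. Hence $\chi$ is Bernoulli.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} I. Benjamini and H. Kesten. Distinguishing sceneries by observing the scenery along a random walk path. \emph{J. Anal. Math.} 69 (1996), 97--135.
\bibitem{BP} N. Berger and Y. Peres. Detecting the trail of a random walker in a random scenery. arXiv:1210.0314.
\bibitem{HK} M. Harris and M. Keane. Random coin tossing. \emph{Probab. Theory Related Fields} 109 (1997), 27--37.
\bibitem{HMM} A. Hart, F. Machado and H. Matzinger. Information recovery from observations by a random walk having jump distribution with exponential tails. arXiv:1110.6853.
\bibitem{Hof} C. Hoffman. The scenery factor of the $[T,T^{-1}]$ transformation is not loosely Bernoulli. \emph{Proc. Amer. Math. Soc.} 131 (2003), 3731--3735.
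\bibitem{dHS} F. den Hollander and J. E. Steif. Mixing properties of the generalized $T,T^{-1}$-process. \emph{J. Anal. Math.} 72 (1997), 165--202.
\bibitem{survey} F. den Hollander and J. E. Steif. Random walk in random scenery: a survey of some recent results. \emph{IMS Lecture Notes Monogr. Ser.} 48 (2006), 53--65.
\bibitem{Kal} S. Kalikow. $T,T^{-1}$ transformation is not loosely Bernoulli. \emph{Ann. of Math.} 115 (1982), 393--409.
\bibitem{KdH} M. Keane and F. den Hollander. Ergodic properties of color records. \emph{Physica A} 138 (1986), 183--193.
\bibitem{Law} G. F. Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LeM} J. Lember and H. Matzinger. Information recovery from a randomly mixed up message-text. \emph{Electron. J. Probab.} 13 (2008), 396--466.
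\bibitem{LPP} D. Levin, R. Pemantle and Y. Peres. A phase transition in random coin tossing. \emph{Ann. Probab.} 29 (2001), 1637--1669.
\bibitem{LM} M. L\"owe and H. Matzinger. Scenery reconstruction in two dimensions with many colors. \emph{Ann. Appl. Probab.} 12 (2002), 1322--1347.
\bibitem{LMM} M. L\"owe, H. Matzinger and F. Merkl. Reconstructing a multicolor random scenery seen along a random walk path with bounded jumps. \emph{Electron. J. Probab.} 9 (2004), 436--507.
\bibitem{Mar} K. Marton. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory} 32 (1986), 445--446.
\bibitem{Mat} H. Matzinger. Reconstructing a two-color scenery by observing it along a simple random walk path. \emph{Ann. Appl. Probab.} 15 (2005), 778--819.
\bibitem{Orn} D. Ornstein. Factors of Bernoulli shifts are Bernoulli shifts. \emph{Adv. Math.} 5 (1970), 349--364.
\bibitem{Pet} V. V. Petrov. \emph{Sums of Independent Random Variables}. Springer, 1975.
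\bibitem{St} J. E. Steif. The $T,T^{-1}$-process, finitary codings and weak Bernoulli. \emph{Israel J. Math.} 125 (2001), 29--43.
\end{thebibliography}

\end{document}
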